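\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\W}{\mathbf W}
\newcommand{\ep}{\varepsilon}
\newcommand{\tail}{\operatorname{Tail}}
\newcommand{\capa}{\operatorname{cap}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Wiener's criterion for nonlocal parabolic equations]{Wiener's criterion and potential estimates for nonlocal parabolic equations of $p$-Laplace type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Dirichlet problem for degenerate parabolic equations of fractional $p$-Laplace type, with $p>2$, $s\in(0,1)$ and measurable time dependent kernels, in arbitrary bounded open subsets of space-time. We prove that continuous data are resolutive, and that a boundary point is regular if and only if an explicit series of parabolic capacities diverges. The series does not depend on the kernel. The main tool is a two-sided pointwise estimate of a supersolution by a nonlinear potential of its Riesz measure. As an application we obtain a sharp integral test of Petrovski\u\i\ type.
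\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\noindent
This paper concerns the Dirichlet problem for the equation
\begin{equation}\label{eq}
\partial_tu+Lu=0\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^n\times\R$ is any bounded open set and
\[
Lu(x,t)=\text{P.V.}\int_{\R^n}|u(x,t)-u(y,t)|^{p-2}(u(x,t)-u(y,t))K(x,y,t)\,dy .
\]
The kernel is measurable, symmetric in $x$ and $y$, and satisfies
\begin{equation}\label{ell}
\Lambda^{-1}|x-y|^{-N}\le K(x,y,t)\le\Lambda|x-y|^{-N},\qquad N:=n+sp .
\end{equation}
We always assume that $s\in(0,1)$ and $p>2$.

The interior theory of \eqref{eq} is by now well developed. Str\"omqvist \cite{St} proved that subsolutions are locally bounded, as a first step towards a regularity theory. H\"older continuity was obtained in \cite{DZZ,APT,Li}. Harnack's inequality is due to Kassmann and Weidner \cite{KW} when $p=2$; for $p>2$ see Prasad \cite{Pr} and Cassanello, De Filippis and Stanko \cite{CDS}. Gradient estimates for the model kernel are proved in \cite{GJS}.

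For elliptic equations, the behavior at the boundary is described by Wiener's criterion. Littman, Stampacchia and Weinberger \cite{LSW} extended it to linear equations with measurable coefficients. For equations of $p$-Laplace type its sufficiency is due to Maz'ya, and Kilpel\"ainen and Mal\'y \cite{KM} derived its necessity from two-sided Wolff potential estimates. The nonlocal elliptic counterparts are the potential estimates of Kuusi, Mingione and Sire \cite{KMS}, the resolutivity theorem of Lindgren and Lindqvist \cite{LL} and the Wiener criterion of Kim, Lee and Lee \cite{KLL}.

The parabolic problem is harder. It was settled for the heat equation by Evans and Gariepy \cite{EG}. For the local $p$-parabolic equation, Perron's method and barriers were studied in \cite{KL,BBGP,BBG}, and an upper potential estimate was proved in \cite{LSS}. Wiener criteria and resolutivity in general open sets were obtained for that equation only recently, by Avelin and Parviainen \cite{AP}. For \eqref{eq} we know of no earlier characterization of regular points, even for cylinders and the model kernel, and of no two-sided potential estimate.

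The purpose of this paper is to prove both, together with resolutivity. We first describe the capacity and the potential. Put
\[
Du(x,y,t)=u(x,t)-u(y,t),\qquad d\nu=|x-y|^{-N}dx\,dy,
\]
and define the distribution $D^*F$ by $\langle D^*F,\eta\rangle=\iint F\,D\eta\,d\nu\,dt$. The \emph{capacity} of a compact set $\Gamma\subset\R^{n+1}$ is
\begin{equation}\label{cap}
\capa\Gamma=\inf\Big\{\iint\big(|D\phi|^p+|F|^{p'}\big)\,d\nu\,dt+\iint|f|\,dx\,dt\Big\},
\end{equation}
where $\phi\in C_c^\infty(\R^{n+1})$, $0\le\phi\le1$, $\phi=1$ near $\Gamma$, and $\partial_t\phi+D^*F=f$. This is a fractional variant of the capacities in \cite{DPP,AKP}. It depends only on $n$, $s$ and $p$.

A radius $r$, a time $T$ and a height $a$ are intrinsically related if $Ta^{p-2}=r^{sp}$. We write
\[
h(r,T)=\Big(\frac{r^{sp}}{T}\Big)^{\frac1{p-2}},\qquad r(a,T)=(Ta^{p-2})^{\frac1{sp}} .
\]
Fix $z_0=(x_0,t_0)$, $T_0>0$ and $R\in(0,\infty]$. For $k\ge0$ let
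\[
T_k=2^{-k}T_0,\qquad I_k=[t_0-2T_k,t_0-T_k].
\]
Suppose that a number $m_k(B)\ge0$ is given for each $k$ and each open ball $B\subset\R^n$. A ball $B$ of radius $r$ is called \emph{$k$-heavy} if $m_k(B)>h(r,T_k)r^n$. With $\sup\emptyset=0$, set
\[
M_k(x)=\sup\{h(r,T_k):\ x\in B_r(y)\subset B_R(x_0),\ B_r(y)\text{ is $k$-heavy}\},
\]
and define
\begin{equation}\label{W}
\W_R=\sum_{k=0}^\infty W_k,\qquad
W_k=T_k\int_{\R^n}\frac{\min\{M_k(x),\,h(|x-x_0|,T_k)\}^{p-1}}{|x-x_0|^{n+sp}}\,dx .
\end{equation}
We write $\W_R[\mu]$ when $m_k(B)=\mu(B\times I_k)$ for a measure $\mu$, and $\W_R[E]$ when $m_k(B)=\capa(E\cap(\overline B\times I_k))$ for a closed set $E$.

The upper and lower Perron solutions $\overline Hg$ and $\underline Hg$ are defined in Section \ref{s:weak}. We can now state the main results.

\begin{theorem}\label{t:res}
For every bounded continuous $g:\R^{n+1}\to\R$ we have $\overline Hg=\underline Hg$. This function, denoted by $Hg$, is a continuous weak solution of \eqref{eq} in $\Omega$.
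\end{theorem}

A point $z_0\in\partial\Omega$ is \emph{regular} if $Hg(z)\to g(z_0)$ as $\Omega\ni z\to z_0$, for every such $g$.

\begin{theorem}\label{t:wiener}
Let $E=\R^{n+1}\setminus\Omega$ and $T_0=1$. A point $z_0\in\partial\Omega$ is regular if and only if
\[
\W_\infty[E]=\infty .
\]
In particular, all kernels satisfying \eqref{ell} have the same regular points, and regularity depends only on the part of $\Omega$ where $t<t_0$.
\end{theorem}

The proof rests on the following analogue of the theorem of Kilpel\"ainen and Mal\'y. Here $u_*(z)$ is the essential lower limit of $u$ at $z$ and, as in \cite{St},
\[
\tail^{p-1}(u;x_0,R,t_1,t_2)=\frac{R^{sp}}{t_2-t_1}\int_{t_1}^{t_2}\int_{\R^n\setminus B_R(x_0)}\frac{|u|^{p-1}}{|x-x_0|^{n+sp}}\,dx\,dt .
\]
Constants $c,C$ depend only on $n,s,p,\Lambda$ unless we say otherwise.

\begin{theorem}\label{t:pot}
Let $u\ge0$ be a bounded supersolution in $B_{20R}(x_0)\times(t_0-4T_0,t_0+2T_0)$, and let $\mu=\partial_tu+Lu$ be its Riesz measure. Then
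\[
c\,\W_R[\mu]\le u_*(z_0)\le C\,(\W_R[\mu]+A),
\]
where
\[
A=\Big(\frac{R^{sp}}{T_0}\Big)^{\frac1{p-2}}+\esssup_{t_0-2T_0<t<t_0}\fint_{B_{4R}(x_0)}u\,dx
+\frac{T_0}{R^{sp}}\tail^{p-1}(u;x_0,R,t_0-2T_0,t_0).
\]
\end{theorem}

When $\mu=0$, the upper bound is a local boundedness estimate of the kind proved in \cite{St}. To read \eqref{W}, note that a heavy ball $B_r(y)$ contributes about
\[
h(r,T_k)\,(1+|y-x_0|/r)^{-n-sp}.
\]
This is the size at $x_0$ of a Barenblatt profile centered at $y$, see \cite{Va}. Unlike a Wolff potential, \eqref{W} thus sees small balls far from $x_0$. They act on $z_0$ through the tail, which is superlinear in $u$, and they also act on one another. The main step of the paper, Lemma \ref{l:step}, shows that this interaction only changes the constants.

The series can be computed in concrete cases.

\begin{corollary}\label{c:pet}
Let $\rho:(0,1]\to(0,\infty)$ be continuous and nondecreasing. The origin is regular for $\Omega=\{(x,t):|x|<\rho(-t),\ -1<t<0\}$ if and only if
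\[
\int_0^1\frac{dt}{\rho(t)^{sp}}=\infty .
\]
\end{corollary}

Thus if $\rho(t)=t^{1/sp}|\log t|^b$ for small $t$, the origin is regular exactly when $b\le1/sp$. For the local equation with $p>2$, the origin is irregular already when $\rho(t)=ct^{1/p}$, for every $c>0$, see \cite{BBG}. We do not treat $p\le2$, and we do not track the constants as $s\to1$.

\subsection{Sobolev spaces and capacity}

We write $B^2=B\times B$, and $W^{s,p}_0(B)$ for the functions in $W^{s,p}(\R^n)$ that vanish outside $B$. There is $\chi=\chi(n,s,p)>1$ such that, for balls of radius between $1$ and $4$,
\begin{equation}\label{sob}
\|f\|_{L^{p\chi}(B)}^p\le C\int_{B^2}|Df|^p\,d\nu+C\int_B|f|^p\,dx,
\end{equation}
see \cite{DPV}. We put $f^\circ=\frac12(f(x)+f(y))$ and $\hat f=\max\{f(x),f(y)\}$, so that
\[
D(fg)=f^\circ Dg+g^\circ Df .
\]

Convolution commutes with $D$ and $D^*$. Hence in \eqref{cap} we may allow nonsmooth compactly supported $\phi$ and finite measures $f$. It is immediate from the definition that the capacity is monotone, and continuous along decreasing sequences of compact sets. Moreover,
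\begin{equation}\label{capest}
\tfrac12|B_r|\le\capa(\overline B_r\times J)\le C(r^n+|J|r^{n-sp})
\end{equation}
for every compact interval $J$, possibly a point. For the upper bound take a product of cutoff functions and $F=0$. For the lower bound test $\partial_t\phi+D^*F=f$ with $\phi$ up to a time in $J$.

\subsection{Weak solutions}\label{s:weak}

Let
\[
\A u=\tfrac12K|x-y|^N|Du|^{p-2}Du,\qquad \E(u,\eta)=\int\A u\,D\eta\,d\nu .
\]
All sub- and supersolutions in this paper are bounded, and are defined for all $x\in\R^n$ at the times considered. An inequality such as $u\ge0$ refers to all of $\R^n$ unless a set is specified, and is understood almost everywhere.

\begin{definition}
A bounded function $u$ is a \emph{supersolution} in an open set $U\subset\R^{n+1}$ if $Du\in L^p(B^2\times J,d\nu\,dt)$ whenever $B\times J\Subset U$, and
\[
\int\eta\,d\mu_u:=-\iint u\,\partial_t\eta\,dx\,dt+\int\E(u,\eta)\,dt\ge0
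\]
for all nonnegative $\eta\in C_c^\infty(U)$. The measure $\mu_u$ is its \emph{Riesz measure}. We call $u$ a \emph{subsolution} if $-u$ is a supersolution, and a \emph{solution} if it is both.
\end{definition}

\begin{definition}
The \emph{upper class} of $g$ consists of the supersolutions $u$ in $\Omega$ such that $u=g$ outside $\Omega$, $u=u_*$ everywhere in $\Omega$, and $\liminf_{\Omega\ni z\to z'}u(z)\ge g(z')$ for all $z'\in\partial\Omega$. Its pointwise infimum is $\overline Hg$. The \emph{lower class} of $g$ consists of the negatives of the upper class of $-g$, and its supremum is $\underline Hg$.
\end{definition}

A \emph{Lebesgue instant} is a Lebesgue point of $t\mapsto u(\cdot,t)\in L^1_{loc}(\R^n)$. Test functions that depend on $u$ are justified between Lebesgue instants by mollification in time, as in \cite[Section 2.1]{St}. If $a=h(r,T)$, the rescaling $a^{-1}u(rx,Tt)$ preserves \eqref{ell}. We also use the following standard facts.

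\begin{itemize}
\item[(S1)] Being a supersolution is a local property. It is preserved by adding a constant and by taking the minimum with a constant, cf.\ \cite[Lemma 2.1]{St}.
\item[(S2)] An a.e.\ limit $u$ of uniformly bounded supersolutions $u_i$ is a supersolution. Indeed, Caccioppoli's inequality bounds $Du_i$ locally in $L^p$, so $\A u_i\rightharpoonup\A u$ locally in $L^{p'}$.
\item[(S3)] Let $v$ be a subsolution and $u$ a supersolution in $U$. If for each $\ep>0$ the function $(v-u-\ep)_+$ vanishes outside a compact subset of $U$, then $v\le u$. The same holds in a cylinder $B\times J$ if $(v-u)_+\in L^p(J;W_0^{s,p}(B))$ vanishes initially. In both cases one tests with this function and uses the monotonicity of $\A$.
\item[(S4)] Cauchy problems in $\R^n$ and Cauchy--Dirichlet problems in balls, with initial data in $L^2$, are uniquely solvable in the energy class, also in the presence of a monotone Lipschitz term of order zero. This is the theory of monotone operators, see \cite{Sh} and \cite[Section 1.2]{St}.
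\item[(S5)] Solutions are locally H\"older continuous, with estimates that are uniform over uniformly bounded families \cite{APT,Li}.
\end{itemize}

\section{Estimates for supersolutions}

\subsection{Caccioppoli estimates}

For $v\ge0$ we define the flux
\[
\Phi(v;B_r)=r^{-sp}\int_{B_{3r}}v^{p-1}dx+\int_{B_{3r}^2}|Dv|^{p-1}\frac{|x-y|}{r}\,d\nu .
\]
If $\zeta\in C_c^\infty(B_{2r})$, $0\le\zeta\le1$ and $|\nabla\zeta|\le C/r$, then separating $B_{3r}^2$ from its complement gives
\begin{equation}\label{flux}
-C\Phi(v;B_r)-Cr^n\int_{\R^n}\frac{v^{p-1}}{(r+|x|)^N}\,dx\le\E(v,\zeta)\le C\Phi(v;B_r).
\end{equation}
The first lemma uses Moser's negative powers, as in the local theory \cite{Ku}.

\begin{lemma}\label{l:rh}
There are $\alpha,\gamma\in(0,1)$, depending only on $n,s,p$, with the following property. Let $v\ge0$ be a supersolution in $B_{4r}\times J$ with $\int_{B_{4r}}v\,dx\le ar^n$ for a.e.\ $t\in J$. Put $\sigma=|J|a^{p-2}r^{-sp}$. Then
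\[
\int_J\int_{B_{3r}}v^{p-1+\gamma}dx\,dt\le C(1+\sigma)a^{1+\gamma}r^N,\qquad
\int_J\Phi(v;B_r)\,dt\le C(\sigma^\alpha+\sigma)ar^n .
\]
\end{lemma}

\begin{proof}
By scaling and subdividing $J$, we may assume that $r=a=1$ and $\sigma=|J|\le1$. Let $\kappa=1-1/\chi$, $\gamma=\kappa/(2p)$ and $V=v+1$. For $3\le\rho<\rho'\le4$, take a cutoff function $\zeta(x)$ that equals $1$ in $B_\rho$ and is supported in $B_{(\rho+\rho')/2}$. We test with $V^{-\gamma}\zeta^p$. The time term is bounded by $C$. If $V(x)\ge V(y)$, then $|DV|\le\hat V$, and Young's inequality gives
\begin{align*}
-|DV|^{p-1}D(V^{-\gamma}\zeta^p)
&=|DV|^{p-1}\big[(V(y)^{-\gamma}-V(x)^{-\gamma})\zeta(y)^p-\hat V^{-\gamma}D(\zeta^p)\big]\\
&\ge\tfrac\gamma2|DV|^p\hat V^{-1-\gamma}\zeta(y)^p-C\hat V^{p-1-\gamma}|D\zeta|^p .
\end{align*}
Here we used $|D(\zeta^p)|\le C\zeta(y)^{p-1}|D\zeta|+C|D\zeta|^p$. We apply this in $B_{\rho'}^2$. For $y\notin B_{\rho'}$ we use instead $|DV|^{p-2}DV\le V(x)^{p-1}$. The result is
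\begin{equation}\label{G}
G(\rho):=\int_J\int_{B_\rho^2}\frac{|DV|^p}{\hat V^{1+\gamma}}\,d\nu\,dt\le C+\frac{C}{(\rho'-\rho)^p}\int_J\int_{B_{\rho'}}V^{p-1-\gamma}dx\,dt .
\end{equation}
The function $Z=V^{(p-1-\gamma)/p}$ satisfies $|DZ|^p\le|DV|^p\hat V^{-1-\gamma}$. By H\"older's inequality, $\int Z^pV^\kappa\le\|Z\|_{p\chi}^p(\int V)^\kappa$ on $B_\rho$. Hence \eqref{sob}, \eqref{G} and Young's inequality yield
\[
Y(\rho):=\int_J\int_{B_\rho}V^{p-1-\gamma+\kappa}dx\,dt\le\tfrac12Y(\rho')+C(\rho'-\rho)^{-C}.
\]
The usual iteration gives $Y(7/2)\le C$, and then $G(3)\le C$. The first estimate follows. Next, H\"older's inequality shows that
\[
\int_J\int_{B_3^2}|Dv|^{p-1}|x-y|\,d\nu\,dt\le CG(3)^{1/p'}\Big(\int_J\int_{B_3}V^{(1+\gamma)(p-1)}dx\,dt\Big)^{1/p}.
\]
Since $(1+\gamma)(p-1)<p-1-\gamma+\kappa$, the last integral is bounded by a constant times a positive power of $|J|$. This proves the second estimate.
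\end{proof}

The next two lemmas compare mass, Riesz measure and capacity.

\begin{lemma}\label{l:masscap}
Let $a=h(r,T)$, $\eta\in(0,1]$ and $J=(-3T,-3T/4)$. Let $v\ge0$ be a supersolution in $B_{4r}\times J$ with $\int_{B_{4r}}v\,dx\le m:=\eta ar^n$ for a.e.\ $t\in J$. Put $Q=\overline B_r\times[-2T,-T]$. Then $\mu_v(Q)\le Cm$. If $v\ge\omega>0$ near a compact set $\Gamma\subset Q$, then $\capa\Gamma\le C(\omega)m$.
\end{lemma}

\begin{proof}
Take $\zeta\in C_c^\infty(B_{2r}\times J)$ with $0\le\zeta\le1$, $\zeta=1$ near $Q$, $|\nabla\zeta|\le C/r$ and $|\partial_t\zeta|\le C/T$. The first claim follows by testing with $\zeta$ and using \eqref{flux} and Lemma \ref{l:rh}.

Let $w=\min\{v,\omega\}$, and let $F=\A w$ in $B_{3r}^2$ and $F=0$ elsewhere. Lemma \ref{l:rh} gives $\int_J\Phi(w;B_r)\,dt\le Cm$. Since $w\ge0$,
\[
\tilde\mu:=\partial_tw+D^*F+Cr^{-sp}w^{p-1}\ge\mu_w\ge0\quad\text{in }B_{2r}\times J .
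\]
Testing this with $\zeta$ and with $(\omega-w)\zeta$, we obtain
\[
\int\zeta\,d\tilde\mu\le Cm,\qquad\int_J\int_{B_{3r}^2}\zeta^\circ|Dw|^p\,d\nu\,dt\le C\omega m .
\]
As $w^p\le\omega w^{p-1}$, it follows that $\iint(|D(\zeta w)|^p+|\zeta^\circ F|^{p'})\,d\nu\,dt\le C\omega m$. By the product rule, $\partial_t(\zeta w)+D^*(\zeta^\circ F)=f$, where
\[
\langle f,\xi\rangle=\int\xi\zeta\,d\tilde\mu+\iint\xi\,(w\partial_t\zeta-Cr^{-sp}\zeta w^{p-1})\,dx\,dt-\iint\xi^\circ F\,D\zeta\,d\nu\,dt .
\]
Thus $f$ is a measure of total variation at most $Cm$. Using $\phi=\zeta w/\omega$ in \eqref{cap}, we get $\capa\Gamma\le C(\omega^{1-p}+\omega^{1-p'}+\omega^{-1})m$.
\end{proof}

\begin{lemma}\label{l:mucap}
Let $u$ be a supersolution in $\R^{n+1}$ with $0\le u\le\lambda\le1$. Then $\mu_u(\Gamma)\le C\lambda^{1/(p-1)}\capa\Gamma$ for every compact set $\Gamma$.
\end{lemma}

\begin{proof}
Let $\phi,F,f$ be as in \eqref{cap} and put $\xi=(2\lambda-u)^2\phi^{p-1}$. We test with $\lambda\phi^p$ and with $(\lambda-u)\phi^p$, and add. Since $\frac12(2\lambda-u)^2\partial_t(\phi^p)=\frac p2\xi\,\partial_t\phi$, this gives
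\[
\lambda\mu_u(\Gamma)\le\frac p2\iint f\xi\,dx\,dt-\frac p2\iint F\,D\xi\,d\nu\,dt+\int\E(u,(2\lambda-u)\phi^p)\,dt .
\]
We have $|D\xi|\le C\lambda^2|D\phi|+C\lambda\hat\phi|Du|$ and
\[
\A u\,D((2\lambda-u)\phi^p)\le-c\hat\phi^p|Du|^p+C\lambda^p|D\phi|^p .
\]
By Young's inequality and $p'<2<p$, the number $\lambda\mu_u(\Gamma)$ is at most $C\lambda^{p'}$ times the expression minimized in \eqref{cap}.
\end{proof}

\subsection{Positivity of supersolutions}

The results of this subsection are forms of the weak Harnack inequality. We prove them in the shape that we need.

\begin{lemma}\label{l:persist}
Let $a=h(r,T)$ and $\eta\in(0,1]$. Let $v\ge0$ be a supersolution in $B_{5r}\times J$, where $J\supset[t_1,t_1+\eta T]$. Suppose that $t_1$ is a Lebesgue instant with $\int_{B_r}v(x,t_1)\,dx\ge\eta ar^n$. Then
\[
\int_{t_1}^{t_1+\eta T}\int_{B_{2r}}v^{p-1}dx\,dt\ge c(\eta)ar^N .
\]
\end{lemma}

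\begin{proof}
Let $r=T=1$. Let $w$ be the solution in $B_4$ with zero exterior data whose value at $t_1$ is the multiple of $v(\cdot,t_1)\mathbf 1_{B_1}$ with integral $\eta$. Then $0\le w\le v$ by (S3). Testing with $\min\{w/\ep,1\}$ and letting $\ep\to0$ shows that $\int w\,dx\le\eta$ at all times. Take $\zeta$ as in \eqref{flux} with $\zeta=1$ in $B_1$. By Lemma \ref{l:rh},
\[
\int w(x,t)\zeta\,dx\ge\eta-C\eta(t-t_1)^\alpha\ge\eta/2\quad\text{for }0<t-t_1\le\min\{c,\eta\}.
\]
The claim follows from Jensen's inequality.
\end{proof}

In the next lemma the tail drives a time dependent level. This idea goes back to Silvestre; see \cite{Pr} for its history and its use for \eqref{eq}, and compare \cite{KW}.

\begin{lemma}\label{l:tail}
Let $a=h(r,T)$, let $v\ge0$ be a supersolution in $B_{2r}\times(-4T,2T)$, and let $-3T\le t_1<t_2\le0$. If
\[
\int_{t_1}^{t_2}\int_{\R^n}\frac{v^{p-1}}{(r+|x|)^N}\,dx\,dt\ge\eta a>0,
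\]
then $v\ge c(\eta)a$ in $B_r\times(t_2,T)$.
\end{lemma}

\begin{proof}
Let $r=T=1$. For $b\in(0,1)$ put
\[
P(t)=\Lambda^{-1}\int_{\R^n}(v(y,t)-b)_+^{p-1}(2+|y|)^{-N}dy .
\]
If $b=b(\eta)$ is small, then $\int_{t_1}^{t_2}P\,dt\ge c\eta-Cb^{p-1}\ge b$. So there is a Lipschitz function $\ell(t)$ with $0\le\ell'\le P$, $\ell=0$ for $t\le t_1$, and $\ell=b$ for $t\ge t_2$. Let $w=(\ell-v)_+$. Then $0\le w\le b$, and $w=0$ for $t\le t_1$. Let $\xi\ge0$ be supported in $B_2$ and vanish where $w=0$. Superadditivity of the $(p-1)$th power, applied to the pairs with $v(x)<\ell\le v(y)$, gives
\begin{equation}\label{good}
-\E(v,\xi)\ge\E(w,\xi)+P(t)\int\xi\,dx .
\end{equation}

Put $b_j=(1-2^{-j})b/2$, $\rho_j=1+2^{-j}$, $w_j=(w-b_j)_+$ and $A_j(t)=\{x\in B_{\rho_j}:w>b_j\}$. Let $\zeta\in C_c^\infty(B_{\rho_j})$ be a cutoff function for $B_{\rho_{j+1}}$, and test with $\xi=w_j\zeta^p$. The last term of \eqref{good} absorbs the term containing $\ell'$, so
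\[
\frac12\frac d{dt}\int w_j^2\zeta^p\,dx+\E(w,w_j\zeta^p)\le0 .
\]
If $w>b_j$ at both $x$ and $y$, the integrand of $\E$ is at least $c|Dw_j|^p\hat\zeta^p-Cb^p|D\zeta|^p$. If $w(x)>b_j\ge w(y)$, it is at least $c|Dw_j|^p\zeta(x)^p$. Therefore
\[
\esssup_{t<1}\int_{B_{\rho_{j+1}}}w_j^2\,dx+\int_{t_1}^1\int_{B_{\rho_{j+1}}^2}|Dw_j|^p\,d\nu\,dt\le C2^{jp}b^2Y_j,
\]
where $Y_j=b^{p-2}\int_{t_1}^1|A_j(t)|\,dt$. Since $w_j\ge2^{-j-2}b$ in $A_{j+1}$, this and \eqref{sob} give
\[
\esssup_{t<1}|A_{j+1}(t)|\le C^{j+1}Y_j,\qquad b^{p-2}\int_{t_1}^1|A_{j+1}(t)|^{1/\chi}dt\le C^{j+1}Y_j .
\]
Hence $Y_{j+1}\le C^{j+1}Y_j^{2-1/\chi}$. As $Y_0\le Cb^{p-2}$ and $p>2$, we have $Y_j\to0$ if $b$ is small. Thus $w\le b/2$ in $B_1\times(t_1,1)$, and $v\ge b/2$ in $B_1\times(t_2,1)$.
\end{proof}

\begin{proposition}\label{p:pos}
There are $c_0,c_1\in(0,1)$ with the following property. Let $a=h(r,T)$, and let $v$ be a supersolution in $B_{20r}\times(-4T,2T)$ such that
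\begin{equation}\label{neg}
v\ge-c_0a(1+|x|/r)^s\quad\text{in }\R^n\times(-4T,2T).
\end{equation}
Then $v\ge c_1a$ in $B_r\times(-T/2,T)$ in each of the following cases:
\begin{itemize}
\item[(i)] $\int_{B_{4r}}v_+\,dx\ge ar^n$ for a set of $t\in(-2T,-T)$ of positive measure;
\item[(ii)] $\mu_v(B_r\times[-2T,-T])>ar^n$;
\item[(iii)] $v\ge\omega>0$ near a compact set $\Gamma\subset\overline B_r\times[-2T,-T]$ with $\capa\Gamma>ar^n$.
\end{itemize}
In case {\rm(iii)} the constants also depend on $\omega$. Moreover, $v\ge c_1a$ in $B_r\times(-T/4,T)$ if
\begin{itemize}
\item[(iv)] $\int_{-T/2}^{-T/4}\int_{\R^n}v_+^{p-1}(r+|x|)^{-N}dx\,dt\ge a$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $v\ge0$. Case (iv) is Lemma \ref{l:tail}. In the other cases there is a Lebesgue instant $t_1\in(-3T,-3T/4)$ with $\int_{B_{4r}}v(x,t_1)\,dx\ge\eta ar^n$, where $\eta>0$ depends only on the data and, in case (iii), on $\omega$. For (ii) and (iii) this follows from Lemma \ref{l:masscap}. We apply Lemma \ref{l:persist} in $B_{4r}$, on a time interval of length at most $T/4$, and then Lemma \ref{l:tail}. This gives the lower bound, with a constant that we call $2c_1$.

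In general, let $v_1=v+41c_0a$, which is nonnegative in $B_{40r}$. Let $\tilde K=2^{p-2}K$ if $v_1$ is negative at $x$ or at $y$, and $\tilde K=K$ otherwise. For $x\in B_{20r}$ and $v_1(y)<0$ we have
\[
K\,(v_1(x)-v_1(y))^{p-1}\le\tilde K\,v_1(x)^{p-1}+\tilde K\,|v_1(y)|^{p-1}.
\]
By \eqref{neg}, the integral of the last term over such $y$ is at most $Cc_0a/T$, because $s(p-1)<sp$. Hence
\[
\tilde v=(v_1)_++Cc_0a(4+t/T)
\]
is a nonnegative supersolution in $B_{20r}\times(-4T,2T)$ for the kernel $\tilde K$, with Riesz measure at least $\mu_v$. Since $\tilde v\ge v_+$, it inherits each of (i)--(iv). Finally $\tilde v\le v+Cc_0a$ in $B_r$, so it suffices to take $c_0$ small compared with $c_1$.
\end{proof}

\begin{corollary}\label{c:lsc}
If $u$ is a supersolution in $U$, then $u=u_*$ a.e.\ in $U$.
\end{corollary}

\begin{proof}
Always $u_*\le u$ a.e. Suppose that the origin is a Lebesgue point of $u$ with respect to the cylinders $B_r\times(-r^{sp},r^{sp})$. Fix $a>0$ and let $T=a^{2-p}r^{sp}$. For small $r$ the bounded function $v=u-u_*(0)$ satisfies \eqref{neg}. Since $v_*(0)=0$, condition (i) fails. Letting $r\to0$ gives $u(0)\le u_*(0)+Ca$, and $a$ was arbitrary.
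\end{proof}

\subsection{The lower potential estimate}

From now on $z_0=(0,0)$. For $f\ge0$ let
\[
\I_T(f)=T\int_{\R^n}\min\{f,h(|x|,T)\}^{p-1}|x|^{-N}dx,
\]
so that $W_k=\I_{T_k}(M_k)$. Since $Th(|x|,T)^{p-1}|x|^{-N}=h(|x|,T)|x|^{-n}$, splitting the integral at $|x|=r(a,T)$ gives, for every constant $a>0$,
\begin{equation}\label{Ia}
\I_T(a)=Ca,\qquad\I_T(f)\le Ca+CT\int_{\R^n}\frac{f^{p-1}}{(r(a,T)+|x|)^N}\,dx .
\end{equation}
We state the lower bound for general $m_k$, since we need it both for measures and for capacities.

\begin{proposition}\label{p:low}
Let $u\ge0$ be a supersolution in $B_{20R}\times(-4T_0,2T_0)$. Suppose that there are $c_0,c_1>0$ such that, for every $k$, every $k$-heavy ball $B_r(y)\subset B_R$ and every $l\le u_*(0)$,
\begin{equation}\label{P}
\begin{aligned}
&u\ge l-c_0h(r,T_k)(1+|x-y|/r)^s\ \text{ in }\R^n\times(-4T_k,2T_k)\\
&\qquad\Longrightarrow\quad u\ge l+c_1h(r,T_k)\ \text{ in }B_r(y)\times(-T_k/2,T_k).
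\end{aligned}
\end{equation}
Then $\W_R\le C(c_0,c_1)\,u_*(0)$.
\end{proposition}

\begin{proof}
We may decrease $c_0,c_1$ so that they also serve in Proposition \ref{p:pos}(iv). The constants in this proof may depend on them.

\emph{Step 1.} We claim that there are $C_0$ and $c_2\in(0,1)$ with the following property. If $T=T_k$, $l\le u_*(0)$, $d\ge0$, $W_k>C_0d$ and
\begin{equation}\label{env}
u\ge l-d^{2/p}T^{-1/p}|x|^s\quad\text{in }\R^n\times(-4T,2T),
\end{equation}
then
\begin{equation}\label{gain}
u\ge l+c_2W_k\quad\text{in }\{x:h(|x|,T)<c_2W_k\}\times(-T/4,T).
\end{equation}

Let $a=\ep W_k$ and $\rho=r(a,T)$. Since $W_k\le Ch(R,T)$ by \eqref{Ia}, we have $\rho\le R$ for small $\ep$. If $C_0$ is large, depending on $\ep$, then \eqref{env} implies
\begin{equation}\label{env2}
u\ge l-\tfrac12c_0a(|x|/\rho)^s .
\end{equation}
Let $x'$ lie in a $k$-heavy ball $B_r(y)\subset B_R$ with $h:=h(r,T)\ge a(1+|x'|/\rho)^s$. Then $r\ge\rho$, and so $a(r/\rho)^s\le a(r/\rho)^{sp/(p-2)}=h$. For every $x$ it follows that
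\[
a(|x|/\rho)^s\le a(|x'|/\rho)^s+h(|x-x'|/r)^s\le2h(1+|x-y|/r)^s .
\]
Thus \eqref{P} applies to this ball. Taking the supremum over all heavy balls, we find that
\[
M_k(x')\le a(1+|x'|/\rho)^s+c_1^{-1}(u_*(x',t)-l)_+
\]
for all $x'$ and all $t\in(-T/2,T)$. By \eqref{Ia},
\[
W_k\le C'a+C'\int_{-T/2}^{-T/4}\int_{\R^n}\frac{(u-l)_+^{p-1}}{(\rho+|x|)^N}\,dx\,dt,
\]
with $C'$ independent of $\ep$. If $\ep\le1/(2C')$, the double integral is at least $a$. By \eqref{env2} and Proposition \ref{p:pos}(iv), we obtain \eqref{gain} with $c_2=c_1\ep$.

\emph{Step 2.} We consider only indices in a fixed residue class modulo $4$. Recursively, call $k$ \emph{active} if $W_k>C_1d_k$, where
\[
d_k=\max_{j<k,\ j\text{ active}}2^{-(k-j)/p}W_j,\qquad l_k=c_2\sum_{j<k,\ j\text{ active}}W_j,
\]
and $\max\emptyset=0$. We show by induction that, if $C_1$ is large, \eqref{gain} holds with $l=l_k$ for every active $k$.

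Let $k$ be active. The induction hypothesis gives $l_k\le u_*(0)$. Fix $x$, and let $|t|<4T_k$, so that $|t|<T_j/4$ for all $j<k$. Let $i$ be the last active index below $k$ with $h(|x|,T_i)<c_2W_i$. Then $u(x,t)\ge l_i+c_2W_i$. If there is no such index, we put $i=-1$ and use $u\ge0$. In both cases $l_k-u(x,t)$ is at most the sum of $c_2W_j$ over the active $j$ with $i<j<k$. For these $j$ we have $c_2W_j\le h(|x|,T_j)$, and hence
\[
c_2W_j\le W_j^{2/p}h(|x|,T_j)^{1-2/p}\le2^{-(k-j)(1/p-2/p^2)}d_k^{2/p}T_k^{-1/p}|x|^s .
\]
Since $p>2$, summation gives \eqref{env} with $l=l_k$ and $d=Cd_k$. Step 1 applies if $C_1=CC_0$, and the induction is complete.

It follows that $c_2\sum_{j\text{ active}}W_j\le u_*(0)$. The remaining indices satisfy $W_k\le C_1d_k$, and $\sum_kd_k\le C\sum_{j\text{ active}}W_j$. Adding the four residue classes finishes the proof.
\end{proof}

\subsection{The upper potential estimate}

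Let $u$, $\mu$ and $A$ be as in Theorem \ref{t:pot}, and let $W_k$ be the terms of $\W_R[\mu]$. As in \cite{KM,LSS}, we construct an increasing sequence of levels. The excess of $u$ over a level is measured by an intrinsic tail. We call $(\tau,l,d)$ a \emph{state at scale $T$} if $\tau\in(-2T,-T)$ is a Lebesgue instant, $l\ge0$, $d>0$ and
\begin{equation}\label{state}
T\int_{\R^n}\frac{(u(x,\tau)-l)_+^{p-1}}{(r(d,T)+|x|)^N}\,dx\le d .
\end{equation}

\begin{lemma}\label{l:step}
There are constants $\theta=2^{-k_*}\le1/4$, $C_2>1$ and $C$ with the following property. Suppose that $T=T_k$ satisfies $h(R,T)\ge C_2A$, and put
\[
e(T)=\int_{-2T}^{-\theta T/2}\int_{\R^n}\frac{u^{p-1}}{(R+|x|)^N}\,dx\,dt,\qquad X=e(T)+\sum_{i=k}^{k+k_*}W_i .
\]
For every state $(\tau,l,d)$ at scale $T$ there is a state $(\tau',l',d')$ at scale $\theta T$ with
\[
d'\le\tfrac12d+CX,\qquad l\le l'\le l+Cd' .
\]
\end{lemma}

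\begin{proof}
We choose small constants $\ep$, $\delta$ and $\theta$, in this order. We write $h(r)=h(r,T)$, $e=e(T)$, $I=(\tau,-\theta T)$, $f=(u(\cdot,\tau)-l)_+$ and $\Psi(\xi)=(1+\xi)^{-N}$.

\emph{Step 1: an auxiliary supersolution.} By (S4) there is $w\in L^p(I;W^{s,p}_0(B_R))$ with
\[
\partial_tw+L(u+w)-Lu=0\ \text{ in }B_R\times I,\qquad w(\cdot,\tau)=-\min\{u(\cdot,\tau),l\}\ \text{ in }B_R .
\]
Testing with $w_+$ and with $(w+l)_-$ gives $-l\le w\le0$. The function $v=u+w$ is a supersolution in $B_R\times I$ with Riesz measure $\mu$. It has the initial value $f$ in $B_R$, and it equals $u$ outside $B_R$. By (S3) it is nonnegative. Thus
\[
(u-l)_+\le v\le u\quad\text{in }\R^n\times I .
\]

\emph{Step 2: a covering.} Put $m(B)=\esssup_I\int_Bv\,dx$ and $r_0=\min\{r(d,T),R/100\}$. For $y\in B_{R/2}$, let $r_y$ be the largest $r\in[r_0,R/2]$ such that
\begin{equation}\label{dense}
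m(B_r(y))\ge\delta h(r)r^n,
\end{equation}
and let $r_y=r_0$ if there is none. Since $m(B_R)\le CAR^n$, we have $r_y\le R/100$ if $C_2=C_2(\delta)$ is large. By Vitali's lemma there are finitely many disjoint balls $B^j=B_{r_j}(y_j)$, with $r_j=r_{y_j}$, such that the balls $5B^j$ cover $B_{R/2}$.

Let $h_j=h(r_j)$. By maximality, $m(8B^j)\le C\delta h_jr_j^n$. We apply Lemma \ref{l:rh} in $2B^j$ with $a=C\delta h_j$. For every interval $J\subset I$ this gives, with $\beta=\alpha(p-2)$,
\begin{align}
\int_J\Big(\Phi(v;B^j)+r_j^{-sp}\int_{5B^j}v^{p-1}dx\Big)dt&\le C\delta^{1+\beta}\Big(\frac{|J|}T\Big)^\alpha h_jr_j^n,\label{b1}\\
\int_I\int_{5B^j}v^{p-1+\gamma}dx\,dt&\le Ch_j^{1+\gamma}r_j^N.\label{b2}
\end{align}
Define
\[
\Psi_j=\Psi(|y_j|/r_j),\qquad b_j=h_j\Psi_j=\frac{Th_j^{p-1}r_j^n}{(r_j+|y_j|)^N},\qquad S=\sum_jb_j .
\]
We have
\begin{equation}\label{bI}
b_j\le C\,\I_T(h_j\mathbf 1_{B^j}),\qquad\I_T(\ep h_j\mathbf 1_{11B^j})\le C\ep b_j .
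\end{equation}
The first inequality holds for any ball, and follows by integrating over $B^j\setminus B_{r_j/2}(0)$. The second is immediate if $|y_j|\ge22r_j$, and follows from \eqref{Ia} otherwise.

In Steps 3 to 5 we prove that
\begin{equation}\label{S}
S\le\bar d:=C_*d+C(\theta)X,
\end{equation}
where $C_*$ does not depend on $\theta$.

\emph{Step 3: discarding small balls.} Call $j$ \emph{bad} if $h_j\le\ep S$, or if there is $i$ with $y_j\in10B^i$ and $h_j\le\ep h_i$. Call $j$ \emph{good} otherwise. The balls are disjoint, so \eqref{bI} and \eqref{Ia} give
\[
\sum_{j\text{ bad}}b_j\le C\,\I_T(\ep S)+C\sum_i\I_T(\ep h_i\mathbf 1_{11B^i})\le C\ep S .
\]
We fix $\ep$ so that this is at most $S/2$, and no longer track the dependence on $\ep$.

If $i,j$ are good and $3B^i$ meets $3B^j$, then $r_i$ and $r_j$ are comparable. Hence the balls $3B^j$, with $j$ good, have bounded overlap. Also $\sum_{j\text{ good}}\Psi_j\le1/\ep$. Finally, for good $j$ and any $i$,
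\begin{equation}\label{sep}
r_j+|x-y_j|\ge c(r_i+r_j+|y_i-y_j|)\quad\text{for }x\in5B^i,
\end{equation}
because either $|y_i-y_j|\ge10r_i$ or $r_j\ge cr_i$.

In proving \eqref{S} we may assume that $\ep S\ge d+\delta^{-1-\beta}e$. Then every good $j$ satisfies
\begin{equation}\label{big}
h_j>d,\qquad e\le\delta^{1+\beta}h_j .
\end{equation}
In particular $r_j>r_0$, so \eqref{dense} holds for $B^j$.

\emph{Step 4: balls controlled by the data.} We consider three classes of good indices.

(a) Suppose that $|y_j|>R/4$. Since $v\le u$, Lemma \ref{l:persist} applies to $u$ in $B^j$ with $\eta=\min\{\delta,\theta\}/2$ and some $t_1\in I$. Hence
\[
b_j\le Ch_jr_j^NR^{-N}\le C(\delta,\theta)R^{-N}\int_{-2T}^{-\theta T/2}\int_{2B^j}u^{p-1}dx\,dt .
\]
The sum of these $b_j$ is at most $C(\delta,\theta)e$.

(b) Suppose that $\mu(2B^j\times I)\ge\delta h_jr_j^n/4$. Cover $2B^j$ by $C\kappa^{-n}$ balls of radius $\kappa r_j$ contained in $3B^j$. For one of these balls $B'$ and one $i\in\{k,\dots,k+k_*\}$,
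\[
\mu(B'\times I_i)\ge c\delta(k_*+1)^{-1}h_j(\kappa r_j)^n .
\]
Since $h(\kappa r_j,T_i)\le(\kappa^{sp}/\theta)^{1/(p-2)}h_j$, the ball $B'$ is $i$-heavy if $\kappa=\kappa(\delta,\theta)$ is small. The first inequality in \eqref{bI}, applied to $B'$ and $T_i$, gives $b_j\le C(\delta,\theta)\I_{T_i}(M_i\mathbf 1_{3B^j})$. The sum of these $b_j$ is at most $C(\delta,\theta)X$.

(c) Suppose that $\int_{2B^j}f\,dx\ge\delta h_jr_j^n/4$. By \eqref{big}, $r(d,T)+|x|\le3(r_j+|y_j|)$ in $2B^j$. Jensen's inequality gives
\[
b_j\le C(\delta)\,T\int_{2B^j}f^{p-1}(r(d,T)+|x|)^{-N}dx .
\]
By \eqref{state}, the sum of these $b_j$ is at most $C(\delta)d$.

\emph{Step 5: balls filled by other balls.} Let $\mathcal G$ be the set of the remaining good indices, and let $j\in\mathcal G$. We test the equation for $v$ with a cutoff function for $B^j$ supported in $2B^j$. By \eqref{dense}, \eqref{flux} and the failure of (b) and (c),
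\[
\tfrac12\delta h_j\le Cr_j^{-n}\int_I\Phi(v;B^j)\,dt+C\int_I\int_{\R^n}\frac{v^{p-1}}{(r_j+|x-y_j|)^N}\,dx\,dt .
\]
Since $|y_j|\le R/4$, the region $|x|\ge R/2$ contributes at most $Ce$. The rest is covered by the balls $5B^i$. Thus \eqref{b1}, \eqref{sep} and \eqref{big} yield
\[
h_j\le C\delta^\beta h_j+C\delta^\beta\sum_i\frac{h_ir_i^N}{(r_i+r_j+|y_i-y_j|)^N}.
\]
By disjointness, for every $y\in\R^n$ and $r>0$,
\begin{equation}\label{pack}
\sum_{i:\,r_i\le r}(r_i/r)^n\,\Psi(|y_i-y|/r)\le Cr^{-n}\int_{\R^n}\Psi(|x-y|/r)\,dx\le C .
\end{equation}
So the terms with $r_i\le r_j$ add up to at most $Ch_j$. For small $\delta$ they can be absorbed, and we are left with
\[
h_j\le C\delta^\beta\sum_{i:\,r_i>r_j}h_i\Psi(|y_i-y_j|/r_i).
\]
We multiply by $\Psi_j$ and sum over $j\in\mathcal G$:
\[
\sum_{j\in\mathcal G}b_j\le C\delta^\beta\sum_ih_i\sum_{j\in\mathcal G,\ r_j<r_i}\Psi_j\,\Psi(|y_i-y_j|/r_i).
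\]
We claim that the inner sum is at most $C\Psi_i$. For the terms with $r_j+|y_j|\ge\frac12(r_i+|y_i|)$ we have $\Psi_j\le C(r_j/r_i)^n\Psi_i$, and we use \eqref{pack}. For the other terms $r_i+|y_i-y_j|\ge\frac12(r_i+|y_i|)$. Then $\Psi(|y_i-y_j|/r_i)\le C\Psi_i$, and we use $\sum_{j\in\mathcal G}\Psi_j\le1/\ep$. This proves the claim.

Hence $\sum_{j\in\mathcal G}b_j\le C\delta^\beta S$, and we fix $\delta$ so that this is at most $S/4$. Together with Steps 3 and 4 this gives \eqref{S}.

\emph{Step 6: the new state.} Let
\[
d'=\frac{\bar d}{2C_*},\qquad l'=l+C_3\bar d,\qquad J=(-2\theta T,-\theta T),\qquad\rho=r(\bar d,T),
\]
and note that $\rho':=r(d',\theta T)=c(\theta)\rho$. We have $(u-l')_+\le(v-C_3\bar d)_+$. A suitable $\tau'\in J$ therefore exists once we show that
\begin{equation}\label{new}
\int_J\int_{\R^n}\frac{(v-C_3\bar d)_+^{p-1}}{(\rho'+|x|)^N}\,dx\,dt\le d' .
\end{equation}
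If $|y_j|\le10r_j$, then $h_j\le Cb_j\le C\bar d$, and so $r_j\le C\rho$. Consequently, for every $j$,
\begin{equation}\label{near}
r_j+|y_j|\le C(\rho+|x|)\quad\text{for }x\in5B^j .
\end{equation}
We split the integral in \eqref{new} into three parts.

By \eqref{b1} and \eqref{near}, the part where $\rho\le|x|<R/2$ is at most $C\theta^\alpha S\le C\theta^\alpha\bar d$. We fix $\theta$ so that this is at most $d'/3$. This is possible because $C_*$ does not depend on $\theta$.

The part where $|x|\ge R/2$ is at most $Ce$. It is at most $d'/3$ if the constant $C(\theta)$ in \eqref{S} is taken large enough.

Finally, if $5B^j$ meets $B_\rho$, then $B^j\subset B_{C\rho}$ and $h_j\le C\bar d$ by \eqref{near}. By \eqref{b2} and disjointness, the part where $|x|<\min\{\rho,R/2\}$ is at most
\[
C(\rho')^{-N}(C_3\bar d)^{-\gamma}\,\bar d^{\,1+\gamma}\rho^N\le C(\theta)C_3^{-\gamma}\bar d .
\]
This is at most $d'/3$ for large $C_3$, and \eqref{new} follows.
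\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:pot}]
Proposition \ref{p:pos}(ii), applied to $u-l$, gives \eqref{P}. So the lower bound follows from Proposition \ref{p:low}.

For the upper bound, let $T=T_k$, where $k$ is the first index with $h(R,T_k)\ge C_2A$. Since $A\ge h(R,T_0)$, we have $h(R,T)\le CA$. Lemma \ref{l:rh} in $B_R$ and the definition of $A$ give
\[
\int_{-2T}^0\int_{\R^n}u^{p-1}(R+|x|)^{-N}dx\,dt\le CA .
\]
Hence $\sum_{i\ge0}e(\theta^iT)\le CA$. The same bound provides a state $(\tau_0,0,d_0)$ at scale $T$, with $d_0=CA$ so large that $r(d_0,T)\ge R$. Lemma \ref{l:step} now produces states $(\tau_i,l_i,d_i)$ at the scales $\theta^iT$, and summation gives
\[
\sup_il_i\le C\sum_id_i\le C(A+\W_R[\mu])<\infty .
\]
In particular $d_i\to0$ and $\rho_i:=r(d_i,\theta^iT)\to0$. By \eqref{state},
\[
\fint_{B_{\rho_i}}(u(x,\tau_i)-l_i)_+^{p-1}dx\le Cd_i^{p-1}.
\]
The $\tau_i$ are Lebesgue instants that tend to $0$. Therefore $u_*(0)\le\sup_il_i$.
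\end{proof}

\section{The Dirichlet problem}

Throughout this section $E=\R^{n+1}\setminus\Omega$ and $G_k=\{z:\operatorname{dist}(z,E)<1/k\}$.

\subsection{Resolutivity}

In a general open set, no integration by parts formula is available for functions with zero boundary values. We use a one-sided substitute. Let $\mathcal V$ be the class of a.e.\ limits $\psi$ of uniformly bounded functions $\psi_i\ge0$ with the following properties. Each $\psi_i$ vanishes outside a compact subset of $\Omega$, and
\begin{equation}\label{V}
\partial_t\psi_i+D^*F_i\le f_0\quad\text{in }\R^{n+1},
\end{equation}
where $f_0\in L^1(\R^{n+1})$ is fixed, $D\psi_i$ is bounded in $L^p(d\nu\,dt)$, and $F_i$ is bounded in $L^{p'}(d\nu\,dt)$. The class $\mathcal V$ is closed under addition.

\begin{lemma}\label{l:uniq}
Let $v$ be a subsolution and $u$ a supersolution in $\Omega$, with $Du,Dv\in L^p(d\nu\,dt)$. If $(v-u)_+^2\le\psi$ for some $\psi\in\mathcal V$, then $v\le u$.
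\end{lemma}

\begin{proof}
The conditions on $(\psi_i,F_i)$ are preserved by convex combinations. By Mazur's lemma we may therefore assume that $D\psi_i\to D\psi$ strongly in $L^p$.

Let $w=(v-u-\ep)_+$. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ near $0$ and $\vartheta=1$ on $[\ep^2/2,\infty)$. We test the difference of the inequalities for $v$ and $u$ with $e^{-t}w\vartheta(\psi_i)$, and we test \eqref{V} with $\frac12e^{-t}w^2\vartheta'(\psi_i)$. Both test functions are nonnegative and compactly supported in $\Omega$. After $v-u$ and $\psi_i$ have been mollified in time, the two time terms add up to the integral of $\frac12e^{-t}\partial_t(w^2\vartheta(\psi_i))$. Integrating by parts and removing the mollification, we get
\begin{align*}
&\frac12\iint e^{-t}w^2\vartheta(\psi_i)\,dx\,dt+\iint e^{-t}(\A v-\A u)\,D(w\vartheta(\psi_i))\,d\nu\,dt\\
&\qquad\le\frac12\iint e^{-t}f_0w^2\vartheta'(\psi_i)\,dx\,dt-\frac12\iint e^{-t}F_i\,D(w^2\vartheta'(\psi_i))\,d\nu\,dt .
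\end{align*}
Where $w>0$ we have $\psi>\ep^2$. Hence $w\vartheta(\psi_i)\to w$ and $w^2\vartheta'(\psi_i)\to0$ a.e. Moreover,
\[
|D(w\vartheta(\psi_i))|+|D(w^2\vartheta'(\psi_i))|\le C(|Dw|+|D\psi_i|)
\]
with $C$ independent of $i$. So $D(w\vartheta(\psi_i))\to Dw$ and $D(w^2\vartheta'(\psi_i))\to0$ strongly in $L^p$. The right hand side above thus tends to zero. Since $(\A v-\A u)Dw\ge0$, we conclude that $w=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:res}]
Suppose first that $g\in C_c^\infty(\R^{n+1})$. For bounded measurable functions $\kappa_1,\kappa_2\ge0$, let $u=u[\kappa_1,\kappa_2]$ solve
\begin{equation}\label{pen}
\partial_tu+Lu=\kappa_1(g-u)_+-\kappa_2(u-g)_+\quad\text{in }\R^{n+1},
\end{equation}
with $u=0$ before the support of $g$. By comparison, $\min g\le u\le\max g$, and $u$ increases with $\kappa_1$ and decreases with $\kappa_2$. Testing with $u-g$ gives
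\begin{equation}\label{en}
\sup_t\int u^2dx+\iint|Du|^p\,d\nu\,dt+\iint\big(\kappa_1(g-u)_+^2+\kappa_2(u-g)_+^2\big)\,dx\,dt\le C(g).
\end{equation}

Next let $w=(u-g)_+$, and test with $2w\eta$, where $\eta\ge0$ is smooth. Since $Dw$ lies between $0$ and $Du-Dg$, we have $\A u\,Dw\ge-C|Dg|^p$. The product rule gives
\begin{equation}\label{sq}
\partial_t(w^2)+D^*(2w^\circ\A u)\le f_0:=C(g)|\partial_tg|+C\int_{\R^n}\frac{|Dg|^p}{|x-y|^N}\,dy,
\end{equation}
and $f_0\in L^1(\R^{n+1})$. The corresponding inequality holds for $(g-u)_+$, with $-\A u$ in place of $\A u$.

We now take the monotone limits
\begin{gather*}
u_{k,m}=\lim_{j\to\infty}\lim_{i\to\infty}u[j\mathbf 1_{G_k},i\mathbf 1_{G_m}],\qquad
\overline u_k=\lim_{m\to\infty}u_{k,m},\\
\overline u=\lim_{k\to\infty}\overline u_k,\qquad
\underline u=\lim_{m\to\infty}\lim_{k\to\infty}u_{k,m}.
\end{gather*}
By \eqref{en}, $u_{k,m}\ge g$ in $G_k$ and $u_{k,m}\le g$ in $G_m$. By (S2), $u_{k,m}$ is a supersolution outside $\overline G_m$ and a subsolution outside $\overline G_k$. It also satisfies \eqref{sq}. Thus $\overline u$ and $\underline u$ are solutions in $\Omega$ that equal $g$ in $E$, and we take their continuous representatives in $\Omega$.

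A diagonal argument shows that $(\overline u-g)_+^2$ and $(g-\underline u)_+^2$ belong to $\mathcal V$. Twice their sum dominates $(\overline u-\underline u)_+^2$. Lemma \ref{l:uniq} gives $\overline u\le\underline u$.

The function $\overline u_k$ is a supersolution in $\Omega$, and $\overline u_k\ge g$ in $G_k$. By Corollary \ref{c:lsc} it has a representative in the upper class. It is a solution outside $\overline G_k$, so $\overline u_k\to\overline u$ locally uniformly in $\Omega$ by (S5). Hence $\overline Hg\le\overline u$. If $v$ is in the lower class, then $v\le\overline u_k$ a.e.\ by (S3). Therefore $v\le\overline u$ a.e., and then everywhere in $\Omega$, because $\overline u$ is continuous and $v$ equals its essential upper limit. Hence $\underline Hg\le\overline u$ as well. By symmetry, both Perron solutions are at least $\underline u$. Consequently
\[
\overline Hg=\underline Hg=\overline u .
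\]

It remains to approximate. Let $|g|,|g'|\le M$ and $\Omega\Subset B_{R/2}\times J$, where $J=(t_1,t_2)$. By truncation we need only consider upper functions bounded by $M$. Replacing $g$ by $g'$ outside $B_R$ changes $Lu$ in $\Omega$ by at most $\sigma=CM^{p-1}R^{-sp}$, and this is compensated by adding $\sigma(t-t_1)$. Lowering a supersolution outside $\Omega$ leaves it a supersolution in $\Omega$. Hence
\begin{equation}\label{stab}
\sup_\Omega|\overline Hg-\overline Hg'|\le\sup_{B_R\times J}|g-g'|+CM^{p-1}R^{-sp}|J|,
\end{equation}
and the same holds for $\underline H$. The theorem for bounded continuous $g$ now follows from the smooth case and (S2).
\end{proof}

\subsection{Boundary regularity}

Let $z_0=(0,0)$ and $T_k=2^{-k}$. From now on $M_k$ and $W_k$ refer to $\W_\infty[E]$. By \eqref{capest}, a $k$-heavy ball of radius $r$ satisfies
\begin{equation}\label{small}
h(r,T_k)\le C,\qquad r\le CT_k^{1/sp}.
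\end{equation}
Thus $M_k\le C$ and $W_k\le C$. For fixed $R$ and large $k$, restricting to balls contained in $B_R$ does not change $M_k$ in $B_{R/2}$, and so it changes $W_k$ by at most $CT_kR^{-sp}$. Hence the convergence of $\W_R[E]$ depends neither on $R$ nor on the choice of the dyadic number $T_0$.

\begin{proof}[\bf Proof of Theorem \ref{t:wiener}]
\emph{Sufficiency.} Suppose that $\W_\infty[E]=\infty$. By \eqref{stab} and the identity $H(-g)=-Hg$, it suffices to prove that $\liminf_{\Omega\ni z\to0}Hg(z)\ge\lambda$ whenever $g\in C_c^\infty(\R^{n+1})$ and $\lambda<g(0)$.

Choose $R$ and a dyadic $T_0$ such that $g>\lambda$ in $Q=B_{20R}\times(-4T_0,2T_0)$. With the functions of the preceding proof, let $v_j=\min\{\overline u_j,\lambda\}$. This is a supersolution in $\Omega$. It is also a supersolution in $Q\cap G_j$, where it equals its global maximum $\lambda$. By (S1) and (S2), the functions $v_j$ and their decreasing limit $v=\min\{Hg,\lambda\}$ are supersolutions in $Q$.

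Assume that $\omega:=\lambda-v_*(0)>0$. We verify \eqref{P} for $v$, with the constants of Proposition \ref{p:pos}(iii). Let $B\subset B_R$ be $k$-heavy and let $l\le v_*(0)$. If $v$ satisfies the hypothesis in \eqref{P}, then so does each $v_j$. Moreover $v_j-l\ge\omega$ near $E\cap(\overline B\times I_k)$. Proposition \ref{p:pos}(iii) gives the conclusion of \eqref{P} for each $v_j$, and hence for $v$.

Proposition \ref{p:low}, applied to $v$ plus a constant, now gives $\W_R[E]<\infty$. This is a contradiction. Thus $v_*(0)=\lambda$, and the claim follows from the continuity of $Hg$ in $\Omega$.

\emph{Necessity.} Suppose that $\W_\infty[E]<\infty$. By Lemma \ref{l:mucap} we can fix $\lambda\in(0,1]$ such that every supersolution $U$ in $\R^{n+1}$ with $0\le U\le\lambda$ satisfies
\begin{equation}\label{dom}
\mu_U(\Gamma)\le2^{-n-1-\frac{sp}{p-2}}\capa\Gamma\quad\text{for all compact }\Gamma .
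\end{equation}
Let $\ep>0$, and choose $k_0\ge0$ with $\sum_{k\ge k_0}W_k\le\ep$. Take $g\in C_c^\infty(\R^{n+1})$, supported in $\{t>-2^{-k_0}\}$, with $0\le g\le\lambda$ and $g=\lambda$ near the origin.

Let $\tau=2^{-k_1}$ with $k_1>k_0$, and let $m$ be a large integer. With the notation of \eqref{pen}, put
\[
U=\lim_{j\to\infty}u[j\mathbf 1_{G_m\cap\{t<-\tau\}},0].
\]
This is a supersolution in $\R^{n+1}$ with $0\le U\le\lambda$, and it vanishes for $t\le-2^{-k_0}$. Its Riesz measure $\mu$ is supported in $\overline G_m$, and charges only the intervals $I_k$ with $k_0\le k\le k_1+1$. The monotonicity in $\kappa_1$ and $\kappa_2$ shows that
\begin{equation}\label{HU}
Hg\le\overline u_m\le U\quad\text{for }t<-\tau .
\end{equation}

We apply Theorem \ref{t:pot} to $U$, keeping the indexing $T_k=2^{-k}$ for the dyadic scales. By \eqref{en}, the second and third terms of $A$ are at most $C(g)R^{-n/2}$ and $CR^{-sp}$. We choose first $R$ and then the initial dyadic time scale so large that $A\le\ep$.

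Next choose $r_0>0$ with $\sum_{k=k_0}^{k_1+1}h(r_0,T_k)\le\ep$. There is a finite family of balls such that each ball $B\subset B_R$ of radius $r\ge r_0$ lies in a member $B'$ of radius $r'\le2r$. The capacity is continuous along decreasing sequences of compact sets. We can thus fix $m$ so that, for all these $B'$ and all $k_0\le k\le k_1+1$,
\[
\capa(\overline G_m\cap(\overline{B'}\times I_k))\le\capa(E\cap(\overline{B'}\times I_k))+h(r',T_k)(r')^n .
\]
If $B$ is $k$-heavy for $\mu$, the left hand side exceeds $2h(r',T_k)(r')^n$ by \eqref{dom}. Then $B'$ is $k$-heavy for $E$. So the $k$th maximal function of $\mu$ is at most $\max\{M_k,h(r_0,T_k)\}$. By \eqref{Ia} we get $\W_R[\mu]\le C\ep$, and Theorem \ref{t:pot} yields $U_*(0)\le C_4\ep$.

Let $a=2C_4\ep/c_1$ and $r=r(a,\tau)$. Since $U_*(0)<c_1a$, condition (i) of Proposition \ref{p:pos} fails for $U$ with $T=\tau$. Hence $U\le a$ on a subset of $B_{4r}\times(-2\tau,-\tau)$ of positive measure. The constants $C_4$ and $c_1$ depend only on $n,s,p,\Lambda$, so we may choose $\ep$ at the outset such that $a\le\lambda/2$. By \eqref{HU}, $Hg\le\lambda/2$ a.e.\ on that subset. For small $\tau$ such points lie in $\Omega$, because $Hg=g=\lambda$ in $E$ near the origin. The function $g$ does not depend on $\tau$. Letting $\tau\to0$, we obtain
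\[
\liminf_{\Omega\ni z\to0}Hg(z)\le\lambda/2<g(0).
\]
Thus the origin is not regular.
\end{proof}

\subsection*{Estimation of the Wiener series}

We end by computing the series for the domains of Corollary \ref{c:pet}.

\begin{proof}[Proof of Corollary \ref{c:pet}]
Let $k\ge2$ and $\rho_k=\rho(T_k)$. For $t\in I_k$, the time slice of $E$ is contained in $\{|x|\ge\rho_k\}$, with equality at $t=-T_k$. So every $k$-heavy ball has a closure that meets this set. By \eqref{small}, $M_k=0$ in $B_{\rho_k/2}$ as soon as $\rho_k\ge CT_k^{1/sp}$ for a large constant $C$. On the other hand, \eqref{capest} shows that every ball outside $B_{\rho_k}$ with $h(r,T_k)=|B_1|/4$ is $k$-heavy. Thus $M_k\ge c$ for $|x|>\rho_k$. Together with $M_k\le C$ and $W_k\le C$, these facts give
\[
c\min\{1,T_k\rho_k^{-sp}\}\le W_k\le C\min\{1,T_k\rho_k^{-sp}\}.
\]
Since $\rho$ is monotone, $\sum_kW_k$ diverges if and only if $\int_0^1\rho(t)^{-sp}dt$ does. The corollary now follows from Theorem \ref{t:wiener}.
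\end{proof}

\end{document}
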